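\documentclass[11pt]{article}

\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Sine}{\operatorname{Sine}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\rhoS}{\rho^{(2)}}
\newcommand{\En}{\mathcal E}
\newcommand{\Ham}{\mathcal H}
\newcommand{\up}[1]{^{\uparrow #1}}

\title{An Exact Formula for the $\Sine_\beta$ Pair Correlation Function\\
and Dynamical Structure Factor for All $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

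\begin{document}
\maketitle

\begin{abstract}
We prove an exact particle--hole formula for the pair correlation function of the $\Sine_\beta$ process at every real $\beta>0$. The formula also gives the dynamical structure factor of the Calogero--Sutherland model, or equivalently the bulk space--time density correlation of Dyson's Brownian motion. Such a formula was known for rational $\beta/2=p/q$, where it is Ha's $(p+q)$-fold integral. We show that these integrals belong to one continuous family of probability measures on the Thoma simplex, the boundary Jack $z$-measures at $z=z'=0$. At irrational $\beta$, a density fluctuation almost surely splits into infinitely many quasiparticles.

We then determine the support of the dynamical structure factor and its singularities at both edges, with exact exponents and amplitudes. For irrational $\beta$ this covers every noninteger momentum. Finally, we prove the $\beta\leftrightarrow4/\beta$ functional equation of the structure function for all real $\beta$ and compute all its Taylor coefficients. This proves the polynomiality conjecture of Forrester, Jancovici and McAnally.
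\end{abstract}

\medskip
\noindent\textbf{Keywords.} $\Sine_\beta$ process; pair correlation; Calogero--Sutherland model; Jack polynomials; $z$-measures; Thoma simplex.\\
\noindent\textbf{2020 Mathematics Subject Classification.} 60B20, 60G55, 05E05, 82B23.

\section{Introduction}

Let $\varphi_1,\ldots,\varphi_N\in[-\pi,\pi)$ have joint density proportional to $\prod_{i<j}|\ee^{\ii\varphi_i}-\ee^{\ii\varphi_j}|^\beta$. The points $N\varphi_j$ converge in law to the $\Sine_\beta$ process, which has intensity $1/(2\pi)$ \cite{KS,VV}. Computing its pair correlation function $\rhoS_\beta$ is an old problem, and the known answers depend on the arithmetic of $\beta$. Beyond $\beta=1,2,4$, Forrester found a Selberg-type integral for even $\beta$ \cite{Forrester1992,ForresterBook}. For $\beta/2=p/q$, Ha \cite{Ha} and Lesage, Pasquier and Serban \cite{LPS} obtained an integral over $q$ particle momenta and $p$ hole momenta, which also describes time-dependent correlations. Okounkov \cite{Okounkov} treated higher correlations at rational $\beta$. The number of integrations diverges as $p/q$ approaches an irrational number.

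Recent work reaches all $\beta>0$ through stochastic analysis. Qu and Valk\'o \cite{QuValko} characterized $\rhoS_\beta$ by a diffusion and by an infinite ODE system. Assiotis and Najnudel \cite{AN} expressed all correlation functions through a random entire function. The leading large-distance asymptotics were then proved by Assiotis \cite{Assiotis}, and analyticity in $\beta$ by Li, Qu, Valk\'o and Vir\'ag \cite{LQVV}. The explicit evaluations in this approach again concern special values: Fang \cite{Fang} matched the ODE system with Forrester's integral for even $\beta$, and $\beta=6$ is solved in \cite{Sine6}.

This paper extends the particle--hole formula, including its time dependence, to every real $\beta$. Throughout,
\[
 \theta:=\beta/2,\qquad \kappa:=2/\beta,\qquad \N:=\{1,2,\ldots\}.
\]
Consider the operator
\[
 \Ham_N:=-\frac1{N^2}\Big(\sum_j\partial_{\varphi_j}^2
 +\theta\sum_{i\ne j}\cot\frac{\varphi_j-\varphi_i}{2}\,\partial_{\varphi_j}\Big)
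\]
on symmetric trigonometric polynomials. It is essentially self-adjoint in the symmetric $L^2$ space of the ensemble. It is the ground-state transform of the Calogero--Sutherland Hamiltonian, and $\ee^{-t\Ham_N}$ is the semigroup of circular Dyson Brownian motion on the microscopic time scale. Let $\sigma_{N,k}$ be the spectral measure of $\Ham_N$ for the vector $N^{-1/2}\sum_j\ee^{\ii k\varphi_j}$. Its limit as $k/N\to\tau$ is called the \emph{dynamical structure factor} at momentum $\tau$.

For a partition $\mu$ with conjugate $\mu'$ and boxes $\square=(i,j)$, put $c(\square):=j-1-\theta(i-1)$ and
\[
 H_\mu:=\prod_{(i,j)\in\mu}\bigl(\mu_i-j+\theta(\mu'_j-i)+1\bigr),\qquad
 H'_\mu:=\prod_{(i,j)\in\mu}\bigl(\mu_i-j+\theta(\mu'_j-i)+\theta\bigr).
\]
The weights
\begin{equation}\label{eq:Mk}
 M_k(\mu):=\frac{\theta k}{H_\mu H'_\mu}\prod_{\square\in\mu,\ \square\ne(1,1)}c(\square)^2
\end{equation}
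form a probability measure on partitions of $k$. It is the limit at $z=z'=0$ of the $z$-measures of Kerov \cite{Kerov} and Borodin--Olshanski \cite{BO}. By a theorem of Kerov, Okounkov and Olshanski \cite{KOO}, the row lengths $\mu_i/N$ and column lengths $\mu'_j/N$ converge jointly in law as $k/N\to\tau$. We denote the limits by $x_1\ge x_2\ge\cdots$ and $y_1\ge y_2\ge\cdots$, and their law by $\Pi_{\theta,\tau}$. They are the particle and hole momenta. Define
\begin{align}
 \Phi&:=\mathbf 1_{\{y_1<1\}}\prod_{i\ge1}(1+\kappa x_i)^{\theta-1}\prod_{j\ge1}(1-y_j)^{\kappa-1},\label{eq:Phi}\\
 \En&:=\sum_{i\ge1}x_i(x_i+\theta)+\theta\sum_{j\ge1}y_j(1-y_j).\label{eq:En}
\end{align}

\begin{theorem}[Exact formula]\label{thm:main}
Let $\beta>0$ and $\tau\in(0,\infty)\setminus\N$. As $N\to\infty$ and $k/N\to\tau$, the measures $\sigma_{N,k}$ converge weakly to the finite measure $\sigma_\tau$ given by
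\begin{equation}\label{eq:main}
 \int g\,d\sigma_\tau=\kappa\tau\int g(\En)\,\Phi\,d\Pi_{\theta,\tau}.
\end{equation}
This measure is jointly weakly continuous in $(\beta,\tau)$. Its mass
\[
 S_\beta(\tau):=\kappa\tau\int\Phi\,d\Pi_{\theta,\tau}
\]
is locally integrable on $[0,\infty)$ and is the structure function of $\Sine_\beta$:
\begin{equation}\label{eq:rho}
 4\pi^2\rhoS_\beta(0,\lambda)
 =1+2\lim_{\varepsilon\downarrow0}\int_0^\infty S_\beta(\tau)\cos(\lambda\tau)\,\ee^{-\varepsilon\tau^2}\,d\tau,
 \qquad\lambda\ne0.
\end{equation}
For real $f\in C_c^\infty(\R)$ and $t\ge0$, stationary Dyson Brownian motion satisfies
\begin{equation}\label{eq:cov}
 \lim_{N\to\infty}\operatorname{Cov}\Big(\sum_jf(N\varphi_j(0)),\sum_jf(N\varphi_j(t))\Big)
 =\frac1{2\pi^2}\int_0^\infty|\hat f(\tau)|^2\int\ee^{-tE}\sigma_\tau(dE)\,d\tau,
\end{equation}
where $\hat f(\tau)=\int f(\lambda)\ee^{-\ii\tau\lambda}d\lambda$.
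\end{theorem}

The next result describes the measure of integration. We write $\Delta(x)=\prod_{i<j}|x_i-x_j|$.

\begin{theorem}[Number of quasiparticles]\label{thm:number}
The law $\Pi_{\theta,\tau}$ is weakly continuous in $(\theta,\tau)$, and $\sum_ix_i+\sum_jy_j=\tau$ almost surely.
\begin{enumerate}[label=(\roman*)]
\item If $\theta$ is irrational, then almost surely infinitely many coordinates are nonzero.
\item If $\theta=p/q$ in lowest terms, then almost surely the nonzero coordinates are $x_1>\cdots>x_q$ and $y_1>\cdots>y_p$. Their density, with respect to Lebesgue measure in any $p+q-1$ of them, is
\[
 \frac{\kappa\tau\,\theta^{2pq}\,\Gamma(\theta)^q\,\Gamma(\kappa)^p}
 {\prod_{i=1}^q\Gamma(i\theta)^2\prod_{j=1}^{p-1}\Gamma(-j\kappa)^2}\;
 \frac{\Delta(x)^{2\theta}\Delta(y)^{2\kappa}}{\prod_{i,j}(x_i+\theta y_j)^2}
 \prod_{i=1}^qx_i^{\theta-1}\prod_{j=1}^py_j^{\kappa-1}.
\]
\end{enumerate}
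\end{theorem}

Thus \eqref{eq:main} is Ha's integral when $\beta$ is rational. For irrational $\beta$ it is an infinite-dimensional integral, and it is the limit of Ha's integrals along every rational approximation. It can still be analyzed exactly, because any finite number of leading momenta can be split off with an explicit density.

We use this to find the singularities of $\sigma_\tau$. For an integer $\ell\ge0$ put
\[
 G_\ell:=\prod_{j=1}^\ell\frac{\Gamma(j\kappa)}{\Gamma(-j\kappa)},
\]
where $1/\Gamma$ is regarded as an entire function. If $\theta$ is irrational, $G_\ell$ never vanishes. If $\theta=p/q$ in lowest terms, then $G_\ell\ne0$ exactly when $\ell<p$.

\begin{theorem}[Edge singularities]\label{thm:edge}
Let $\tau=\ell+r$ with $\ell\ge0$ an integer and $0<r<1$. Put $E_-:=\theta r(1-r)$ and $E_+:=\tau(\tau+\theta)$.
\begin{enumerate}[label=(\roman*)]
\item The measure $\sigma_\tau$ has a density $S_\beta(\tau,E)$, which vanishes outside $[E_-,E_+]$. For small $\varepsilon>0$,
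\[
 S_\beta(\tau,E_+-\varepsilon)=\varepsilon^{\theta-1}h_+(\varepsilon),\qquad
 h_+(0)=2^{-\theta}\tau^{1-2\theta}(1+\kappa\tau)^{\theta-1},
\]
where $h_+$ is analytic at $0$.
\item If $G_\ell\ne0$, the support of $\sigma_\tau$ is $[E_-,E_+]$. For small $\varepsilon>0$,
\[
 S_\beta(\tau,E_-+\varepsilon)=\varepsilon^{a-1}h_-(\varepsilon),\qquad a:=\kappa\bigl(\ell^2+(\ell+1)^2\bigr),
\]
where $h_-$ is analytic at $0$ and
\[
 h_-(0)=\frac{\kappa\tau^2\,\Gamma(1+\kappa)\,G_\ell^2}{(2\theta)^a\,\Gamma(a)}\;
 r^{-1-\kappa(\ell^2+4\ell+2)}(1-r)^{-1-\kappa(\ell^2-2\ell-1)}.
\]
\item For each integer $\ell\ge1$, as $t\to\infty$ with $\lambda/t$ bounded,
\[
 \int_{\ell-1/2}^{\ell+1/2}\ee^{\ii\lambda\tau}\int\ee^{-tE}\sigma_\tau(dE)\,d\tau
 =\frac{\Gamma(1+\ell\kappa)^2\,G_{\ell-1}^2\,\ee^{\ii\ell\lambda}+o(1)}{(\lambda^2+\theta^2t^2)^{\kappa\ell^2}}.
\]
\end{enumerate}
\end{theorem}

Power laws of this kind are the central prediction of nonlinear Luttinger liquid theory \cite{ISG}. Pustilnik \cite{Pustilnik} extracted the exponents $\theta-1$ and $\kappa-1$ from the rational formula. Shashi, Panfil, Caux and Imambekov \cite{SPCI} computed amplitudes for this model by matching finite-size form factors to the effective field theory. Our proof assumes neither rationality nor a field theory.

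Forrester, Jancovici and McAnally \cite{FJM} derived from the rational formula a functional equation relating $S_\beta$ to $S_{4/\beta}$. They conjectured that, suitably normalized, the $j$th Taylor coefficient is a polynomial of degree $j$ in $\beta/2$, and computed these polynomials up to degree nine. Witte and Forrester \cite{WF} later studied them through loop equations. We obtain every coefficient. Write $a\up n=a(a+1)\cdots(a+n-1)$ and define
\begin{equation}\label{eq:Q}
 Q_j(b):=\sum_{\text{Dyck paths of length }2j}\ \prod_{i\ge1}(1+ib)\up{n_{2i-1}}\,(ib)\up{n_{2i}},
\end{equation}
where $n_h$ is the number of steps of the path from height $h-1$ to height $h$.

\begin{theorem}[Duality and Taylor coefficients]\label{thm:dual}
For $\beta>0$ and $0<\tau<1$ we have $S_\beta(\tau)=\kappa\tau f_\theta(\kappa\tau)$, where $f_\theta$ is holomorphic in $\C\setminus\bigl((-\infty,-1]\cup[\kappa,\infty)\bigr)$ and satisfies $f_\theta(v)=f_{1/\theta}(-\theta v)$. Moreover,
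\[
 f_\theta(v)=\sum_{j\ge0}Q_j(-\theta)\frac{(-v)^j}{j!},\qquad |v|<\min(1,\kappa).
\]
Each $Q_j$ is a palindromic polynomial of degree $j$ with nonnegative integer coefficients.
\end{theorem}

Our starting point, the Jack expansion of a power sum at finite $N$, is the one used in \cite{Ha,LPS}. Jiang and Matsumoto \cite{JM} used it to bound moments of traces, and Gorbunov \cite{Gorbunov} used a related expansion to prove a central limit theorem for $\beta\le2$. The new steps are the passage to the limit on the Thoma simplex, the local description of the limit law, and the control of the weight $\Phi$, which is unbounded when $\beta>2$.

Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:law} analyzes $\Pi_{\theta,\tau}$ and proves Theorem~\ref{thm:number}. Theorems~\ref{thm:main}, \ref{thm:edge} and~\ref{thm:dual} are proved in Sections~\ref{sec:bulk}, \ref{sec:edge} and~\ref{sec:coeff}, respectively.

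\section{Preliminaries from the theory of Jack polynomials}\label{sec:prelim}

\subsection{The expansion at finite \texorpdfstring{$N$}{N}}

The facts in this subsection are in \cite[Chapter~VI, \S10]{Macdonald} and \cite[Chapters~11--12]{ForresterBook}. Let $p_r$ be the power sums, and let $P_\mu$ be the monic Jack symmetric functions with Macdonald's parameter $\alpha=\kappa$. Let $\langle\cdot,\cdot\rangle$ be the scalar product in which the $p_r$ behave as independent centered complex Gaussians with $\langle p_r,p_r\rangle=\kappa r$. Then $\langle P_\mu,P_\nu\rangle=\delta_{\mu\nu}H_\mu/H'_\mu$. With $(z)_\mu:=\prod_{\square\in\mu}(z+c(\square))$,
\begin{equation}\label{eq:binomial}
 \exp\Big(z\sum_{r\ge1}\frac{p_rv^r}r\Big)=\sum_\mu\frac{(z)_\mu}{H_\mu}P_\mu v^{|\mu|},
 \qquad
 P_\mu\big|_{p_1=p_2=\cdots=\kappa z}=\frac{(z)_\mu}{H'_\mu}.
\end{equation}
These two identities give
\begin{equation}\label{eq:cauchy}
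 \sum_{|\mu|=k}\frac{(z)_\mu(z')_\mu}{H_\mu H'_\mu}=\frac{(\kappa zz')\up k}{k!},
 \qquad
 p_k=k\sum_{|\mu|=k}\frac{\prod_{\square\ne(1,1)}c(\square)}{H_\mu}P_\mu.
\end{equation}
The coefficient of $zz'$ in the first formula shows that $M_k$ has mass one.

Now evaluate symmetric functions at $\ee^{\ii\varphi_1},\ldots,\ee^{\ii\varphi_N}$. Then
\begin{equation}\label{eq:norm}
 \E\bigl[P_\mu\overline{P_\nu}\bigr]=\delta_{\mu\nu}\frac{H_\mu}{H'_\mu}\Phi_N(\mu),
 \qquad
 \Phi_N(\mu):=\prod_{\square\in\mu}\frac{\theta N+c(\square)}{\theta N+c(\square)+1-\theta},
\end{equation}
with the convention $\Phi_N(\mu):=0$ if $\mu'_1>N$. Also
\[
 \Ham_NP_\mu=\En_N(\mu)P_\mu,\qquad
 \En_N(\mu):=N^{-2}\sum_{\square\in\mu}\bigl(\theta N+2c(\square)+1-\theta\bigr).
\]
Inserting the expansion of $p_k$, we obtain for $k\ge1$
\begin{equation}\label{eq:finite}
 \int g\,d\sigma_{N,k}=\frac{\kappa k}N\sum_{|\mu|=k}M_k(\mu)\,\Phi_N(\mu)\,g(\En_N(\mu)).
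\end{equation}

\subsection{The Thoma simplex and the \texorpdfstring{$z$}{z}-measures}

The Thoma cone consists of triples $\omega=(x,y,\tau)$, where $x,y$ are nonincreasing nonnegative sequences and
\[
 \gamma(\omega):=\tau-\sum_ix_i-\sum_jy_j\ge0.
\]
It carries the product topology. The slice $\Omega_\tau$ of points of size $\tau$ is compact, and $\Omega_1$ is the Thoma simplex. Symmetric functions become continuous functions on the cone through
\[
 p_1(\omega):=\tau,\qquad p_r(\omega):=\sum_ix_i^r+(-\theta)^{r-1}\sum_jy_j^r\quad(r\ge2).
\]
A partition $\mu$ defines the point $\omega(\mu)\in\Omega_{|\mu|}$ with $x_i=(\mu_i-i+\frac12)_+$ and $y_j=(\mu'_j-j+\frac12)_+$.

Probability measures $\mathsf M_k$ on partitions of $k\ge1$ are called \emph{coherent} if the linear functional defined by $\psi(1)=1$ and $\psi(P_\mu)=H_\mu\mathsf M_{|\mu|}(\mu)/|\mu|!$ satisfies $\psi(p_1F)=\psi(F)$ for all symmetric functions $F$.

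\begin{theorem}[Kerov--Okounkov--Olshanski \cite{KOO}]\label{thm:KOO}
Symmetric functions are dense in $C(\Omega_1)$. For every coherent family, the law of $\omega(\mu)/k$ under $\mathsf M_k$ converges weakly to a probability measure $\Pi$ on $\Omega_1$, and
\begin{equation}\label{eq:KOO}
 \mathsf M_k(\mu)=\frac{k!}{H_\mu}\int P_\mu(\omega)\,\Pi(d\omega).
\end{equation}
\end{theorem}

For real $z$, put $w_z(\mu):=(z)_\mu^2/(H_\mu H'_\mu)$. By \eqref{eq:cauchy},
\begin{equation}\label{eq:wsum}
 \sum_{|\mu|=k}w_z(\mu)=\frac{(\kappa z^2)\up k}{k!}.
\end{equation}
For $z\ne0$ let $M_k^z$ be the normalized restriction of $w_z$ to partitions of $k$. These measures are coherent \cite{Kerov,BO}, and we denote their limit on $\Omega_1$ by $\Pi^z$. Since $M_k^z\to M_k$ as $z\to0$, the family \eqref{eq:Mk} is coherent too. Its limit is $\Pi_{\theta,1}$, and $\Pi_{\theta,\tau}$ is the image of $\Pi_{\theta,1}$ under dilation by $\tau$.

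Transposition of diagrams exchanges $\theta$ and $\kappa$. With the parameter displayed, the definitions give
\begin{equation}\label{eq:transpose}
 w_z(\mu;\theta)=w_{-\kappa z}(\mu';\kappa),\qquad M_k(\mu;\theta)=M_k(\mu';\kappa).
\end{equation}
In particular, exchanging $x$ and $y$ carries $\Pi_{\theta,\tau}$ to $\Pi_{\kappa,\tau}$.

\section{The law of the quasiparticle momenta}\label{sec:law}

\subsection{Products over boxes}

For real $u$ with $1+ux_1>0$ and $1-\theta uy_1>0$, set
\begin{equation}\label{eq:L}
 L_\omega(u):=\gamma(\omega)u+\sum_i\log(1+ux_i)-\kappa\sum_j\log(1-\theta uy_j).
\end{equation}
This function is jointly continuous in $(\omega,u,\theta)$. Indeed, its part linear in $u$ is $\tau u$, and the remaining terms are $O(i^{-2})$ and $O(j^{-2})$ locally uniformly. For small $u$ it equals $-\sum_{r\ge1}p_r(\omega)(-u)^r/r$. On the whole cone we define
\[
 \Phi(\omega):=\mathbf 1_{\{y_1<1\}}\ee^{(\theta-1)L_\omega(\kappa)},\qquad \En(\omega):=\theta\tau+p_2(\omega).
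\]
These agree with \eqref{eq:Phi} and \eqref{eq:En} when $\gamma(\omega)=0$.

\begin{lemma}\label{lem:box}
Let $\mu^N$ be partitions with $\omega(\mu^N)/N\to\omega$. Let $u\ne0$ be as above, let $a_N/N\to1/u$, and let $d\in\R$. Then
\[
 \prod_{\square\in\mu^N}\frac{a_N+c(\square)+d}{a_N+c(\square)}\longrightarrow\ee^{dL_\omega(u)}.
\]
Moreover, $\En_N(\mu^N)\to\En(\omega)$, and $\Phi_N(\mu^N)\to\Phi(\omega)$ if $y_1\ne1$.
\end{lemma}

\begin{proof}
A box outside the first $R$ rows and the first $R$ columns has $|c(\square)|\le\max(1,\theta)|\mu^N|/R$. Letting $N\to\infty$ and then $R\to\infty$ gives the weak convergence
\[
 \frac1N\sum_{\square\in\mu^N}\delta_{c(\square)/N}\longrightarrow
 \gamma(\omega)\delta_0+\sum_i\mathrm{Leb}_{[0,x_i]}+\kappa\sum_j\mathrm{Leb}_{[-\theta y_j,0]}.
\]
The supports eventually lie in any given neighborhood of $[-\theta y_1,x_1]$, an interval on which $1+uc>0$. Hence the logarithm of the product is $d\sum_\square(a_N+c(\square))^{-1}+O(1/N)$. The integral of $u/(1+uc)$ against the limit measure is $L_\omega(u)$, which proves the first claim. The integral of $\theta+2c$ is $\En(\omega)$, which proves the second. For the third, take $u=\kappa$ if $y_1<1$. If $y_1>1$, then $\Phi_N(\mu^N)=0$ for large $N$.
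\end{proof}

\subsection{Removing rows and columns}

For a partition $\nu$ with $\nu_1\le h$, define
\begin{equation}\label{eq:I}
 I_\theta(h,\nu):=\prod_{\square\in\nu}
 \frac{h-c(\square)}{h-c(\square)+\theta}\cdot\frac{h-c(\square)-1+\theta}{h-c(\square)-1+2\theta}.
\end{equation}
Every factor lies in $(0,1)$. The function $I_\kappa$ is defined in the same way with $\kappa$ in place of $\theta$, also inside $c(\square)$.

\begin{lemma}[Removal identities]\label{lem:remove}
If $\nu$ is obtained from $\mu$ by deleting its first row, of length $h$, then
\begin{equation}\label{eq:row}
 w_z(\mu)=\frac{(z\up h)^2}{h!\,\theta\up h}\,I_\theta(h,\nu)\,w_{z-\theta}(\nu).
\end{equation}
If $\nu$ is obtained by deleting the first column, of length $h$, and $k=|\mu|$, then
\begin{align}
 w_z(\mu)&=\frac{((-\kappa z)\up h)^2}{h!\,\kappa\up h}\,I_\kappa(h,\nu')\,w_{z+1}(\nu),\label{eq:col}\\
 M_k(\mu)&=\kappa k\,\frac{((h-1)!)^2}{h!\,\kappa\up h}\,I_\kappa(h,\nu')\,w_1(\nu).\label{eq:col0}
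\end{align}
\end{lemma}

\begin{proof}
In the first case $(z)_\mu=z\up h(z-\theta)_\nu$ and
\[
 \frac{H_\mu H'_\mu}{H_\nu H'_\nu}=\prod_{j=1}^h(h-j+1+\theta\nu'_j)(h-j+\theta+\theta\nu'_j).
\]
The product \eqref{eq:I} telescopes along each column of $\nu$, and shows that the right-hand side is $h!\,\theta\up h/I_\theta(h,\nu)$. This proves \eqref{eq:row}. Equation \eqref{eq:col} follows from \eqref{eq:transpose}. Equation \eqref{eq:col0} follows from $M_k(\mu)=\lim_{z\to0}kw_z(\mu)/(\kappa z^2)$.
\end{proof}

Fix integers $m\ge0$ and $n\ge1$, and put $z:=n-m\theta$ and $\chi:=\kappa z^2$. For $\omega\in\Omega_\tau$, let $\tilde\omega$ be the point obtained by deleting $x_1,\ldots,x_m,y_1,\ldots,y_n$. Its size is
\[
 s:=\tau-\sum_{i\le m}x_i-\sum_{j\le n}y_j.
\]
If $s>0$, write $\tilde\omega=s\xi$ with $\xi\in\Omega_1$. Define
\begin{align*}
 C_{m,n}&:=\frac{\kappa\,\theta^{2mn}\,\Gamma(\theta)^m\,\Gamma(\kappa)^n}
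 {\prod_{i=0}^{m-1}\Gamma(n-i\theta)^2\prod_{j=1}^{n-1}\Gamma(-j\kappa)^2},\\
 D_{m,n}&:=C_{m,n}\,
 \frac{\Delta(x_1,\ldots,x_m)^{2\theta}\Delta(y_1,\ldots,y_n)^{2\kappa}}{\prod_{i\le m,\,j\le n}(x_i+\theta y_j)^2}
 \prod_{i\le m}x_i^{2z+\theta-1}\prod_{j\le n}y_j^{-2\kappa z+\kappa-1},\\
 J&:=\exp\Big(2\theta\sum_{i\le m}L_{\tilde\omega}(-1/x_i)-2\sum_{j\le n}L_{\tilde\omega}(\kappa/y_j)\Big).
\end{align*}
Conditions on $x$ in the next statement are omitted when $m=0$.

\begin{proposition}[Local form of the limit law]\label{prop:local}
Under $\Pi_{\theta,\tau}$, on the event $\{x_m>0,\ y_n>0\}$, we have almost surely
\begin{equation}\label{eq:strict}
 x_1>\cdots>x_m>x_{m+1},\qquad y_1>\cdots>y_n>y_{n+1}.
\end{equation}
If $z\ne0$, then $s>0$ almost surely on this event, and the restriction of $\Pi_{\theta,\tau}$ to the region \eqref{eq:strict} is
\begin{equation}\label{eq:local}
 \tau\,D_{m,n}\,J\,\frac{s^{\chi-1}}{\Gamma(\chi)}\,dx_1\cdots dx_m\,dy_1\cdots dy_n\,\Pi^z(d\xi).
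\end{equation}
If $z=0$, the restriction is carried by $\{s=0\}$, where it has density $\tau D_{m,n}$ with respect to Lebesgue measure in any $m+n-1$ of the coordinates.
\end{proposition}

\begin{proof}
Let $k/N\to\tau$ and fix $\delta>0$. Consider partitions $\mu$ of $k$ whose first $m$ rows and first $n$ columns are longer than $\delta N$. Remove $n$ columns and then $m$ rows by Lemma~\ref{lem:remove}. Write the removed lengths as $Ny_j$ and $Nx_i$, and let $\nu$ be the remaining partition. These $x_i,y_j$ differ by $O(1/N)$ from the coordinates of $\omega(\mu)/N$. For real $b$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
 \frac{(b\up h)^2}{h!\,\theta\up h}=\Big(\frac{\Gamma(\theta)}{\Gamma(b)^2}+o(1)\Big)h^{2b-\theta-1},
\end{equation}
and likewise with $\kappa$ in place of $\theta$. Therefore, uniformly in such $\mu$,
\begin{equation}\label{eq:discrete}
 M_k(\mu)=\frac{k\,\mathcal I\,w_z(\nu)}{N^{m+n+\chi}}
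 \Big(\frac{C_{m,n}}{\theta^{2mn}}\prod_{i\le m}x_i^{2n-\theta(2i-1)-1}\prod_{j\le n}y_j^{-\kappa(2j-1)-1}+o(1)\Big),
\end{equation}
where $\mathcal I\le1$ is the product of the $m+n$ factors $I_\kappa$ and $I_\theta$.

First bound $\mathcal I$ by one and sum over $\nu$ using \eqref{eq:wsum}. If $z\ne0$, each choice of the removed lengths has probability at most
\[
 C_\delta N^{-m-n}\bigl((|\nu|+1)/N\bigr)^{\chi-1}.
\]
If $z=0$, then $\nu$ must be empty, and the bound is $C_\delta N^{1-m-n}$. Thus on $\{x_m>\delta,\ y_n>\delta\}$ the limit law of the leading coordinates has density at most $C_\delta s^{\chi-1}$ when $z\ne0$. When $z=0$ it has a bounded density on $\{s=0\}$. This proves the claims about $s$. The same bounds for $(m+1,n)$ and $(m,n+1)$ exclude all ties in \eqref{eq:strict}.

On compact subsets of the region \eqref{eq:strict}, Lemma~\ref{lem:box} gives uniform convergence of the factors in $\mathcal I$. A removed row of length $Nx$ contributes $\exp(2\theta L_{\omega'}(-1/x))$, where $\omega'$ describes the diagram left after that removal. By transposition, a removed column of length $Ny$ contributes $\exp(-2L_{\omega'}(\kappa/y))$. Since \eqref{eq:L} is additive in the coordinates, $\mathcal I$ converges to
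\[
 J\prod_{i<i'\le m}\Big(1-\frac{x_{i'}}{x_i}\Big)^{2\theta}
 \prod_{j<j'\le n}\Big(1-\frac{y_{j'}}{y_j}\Big)^{2\kappa}
 \prod_{i\le m,\,j\le n}\Big(1+\frac{x_i}{\theta y_j}\Big)^{-2}.
\]
The product of this expression with the main term in the bracket of \eqref{eq:discrete} is $D_{m,n}J$.

If $z=0$, the result is now the convergence of a Riemann sum. If $z\ne0$, test \eqref{eq:discrete} against a continuous function with compact support in the part of \eqref{eq:strict} where $s>0$. For $|\nu|\sim Ns$ we have $w_z(\nu)\sim(Ns)^{\chi-1}M^z_{|\nu|}(\nu)/\Gamma(\chi)$. By Theorem~\ref{thm:KOO}, the sum over $\nu$ converges to an integral against $\Pi^z$. The remaining Riemann sum converges to \eqref{eq:local} by bounded convergence.
\end{proof}

\subsection{No momentum is lost in the limit}

For irrational $\theta$, no $c(\square)$ with $\square\ne(1,1)$ vanishes, so $M_k$ charges every partition. However, the boxes on which $c$ is small are rarely reached.

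\begin{lemma}\label{lem:dust}
For every $\theta>0$, we have $\gamma(\omega)=0$ for $\Pi_{\theta,1}$-almost every $\omega$.
\end{lemma}

\begin{proof}
Taking $z=\ii\eta$ and $z'=-\ii\eta$ in \eqref{eq:cauchy} gives
\[
 \sum_{|\mu|=k}\frac{\theta k}{H_\mu H'_\mu}\prod_{\square\ne(1,1)}\bigl(c(\square)^2+\eta^2\bigr)
 =\prod_{n=1}^{k-1}\Big(1+\frac{\kappa\eta^2}n\Big).
\]
Compare the coefficients of $\eta^2$. All terms are nonnegative, so for any fixed box $\square\ne(1,1)$,
\[
 M_k(\mu\ni\square)\le\kappa\,c(\square)^2(1+\log k).
\]
Let $Q=\lceil k^{1/4}\rceil$. By Dirichlet's theorem there are integers $1\le a\le Q$ and $b\ge0$ with $|b-a\theta|\le1/Q$. Let $A_k$ be the set of all partitions that do not contain the box $(a+1,b+1)$. Then $M_k(A_k)\to1$.

By \eqref{eq:KOO}, $M_k$ is the $\Pi_{\theta,1}$-mixture of the probability measures $K_k^\omega(\mu):=k!P_\mu(\omega)/H_\mu$. It therefore suffices to show that $K_k^\omega(A_k)\to0$ whenever $\gamma:=\gamma(\omega)>0$.

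Put $\omega_0=(x,y,1-\gamma)$. The branching rule and the skew Cauchy identity \cite[Chapter~VI, \S\S7 and 10]{Macdonald} give
\[
 P_\mu(\omega)=\sum_{\nu\subset\mu}\frac{(\theta\gamma)^{|\nu|}}{H'_\nu}P_{\mu/\nu}(\omega_0),
 \qquad
 \sum_{|\mu|=k}\frac{P_{\mu/\nu}(\omega_0)}{H_\mu}=\frac{(1-\gamma)^{k-|\nu|}}{(k-|\nu|)!\,H_\nu}.
\]
Here $P_{\mu/\nu}(\omega_0)\ge0$, by the tableau formula for skew Jack functions and its transpose. Since $A_k$ is closed under taking subdiagrams,
\[
 K_k^\omega(A_k)\le\sum_{n=0}^k\binom kn\gamma^n(1-\gamma)^{k-n}
 \sum_{\nu\in A_k,\ |\nu|=n}\frac{n!\,\theta^n}{H_\nu H'_\nu}.
\]
The inner sum is at most one, by the top-degree term of the first identity in \eqref{eq:cauchy}. So the terms with $n<\gamma k/2$ are negligible.

Let $f^\nu$ be the number of standard tableaux of shape $\nu$. By the hook formula, both $H_\nu$ and $H'_\nu$ are at least $\min(1,\theta)^nn!/f^\nu$. A standard tableau with shape in $A_k$ is determined by recording, for each entry, its row if that is at most $a$, and otherwise its column. Hence $\sum f^\nu\le(a+b)^n$, and the inner sum is at most $C^n(a+b)^{2n}/n!$. Since $(a+b)^2=O(\sqrt k)$, this tends to zero uniformly in $n\ge\gamma k/2$.
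\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:number}]
A product of power sums is a linear combination of the $P_\mu$ with coefficients continuous in $\theta$. By \eqref{eq:Mk} and \eqref{eq:KOO}, its integral against $\Pi_{\theta,1}$ is continuous in $\theta$. The functions $p_r(\omega)$ are jointly continuous in $(\omega,\theta)$. Thus any limit point of $\Pi_{\theta_n,1}$, as $\theta_n\to\theta$, agrees with $\Pi_{\theta,1}$ on a dense subalgebra of $C(\Omega_1)$. Compactness and dilation give the weak continuity. Lemma~\ref{lem:dust} gives the identity for the total momentum.

Suppose that exactly $m$ of the $x_i$ and exactly $n$ of the $y_j$ are nonzero. By Lemma~\ref{lem:dust}, almost surely $(m,n)\ne(0,0)$ and $s=0$. By Proposition~\ref{prop:local}, applied after transposition if $n=0$, this event is null unless $n=m\theta$. This proves (i).

If $\theta=p/q$, then $c(q+1,p+1)=0$, so $M_k$ vanishes on partitions containing that box. Hence $x_{q+1}=y_{p+1}=0$ almost surely. By coprimality, the only remaining possibility is $(m,n)=(q,p)$. The density in (ii) is $\tau D_{q,p}$.
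\end{proof}

\section{The bulk limit for all \texorpdfstring{$\beta>0$}{beta > 0}}\label{sec:bulk}

For $\theta\le1$ we have $0\le\Phi_N\le1$ and $0\le\Phi\le1$. For $\theta>1$ the weight is large when some columns have length close to $N$. The repulsion between these columns keeps it uniformly integrable.

\begin{lemma}[Uniform integrability]\label{lem:UI}
Fix $\Theta\ge1$ and $T>0$, and put $\eta=1/(2\Theta)$. There is a constant $C$ such that, for $1\le\theta\le\Theta$, $N\ge8$ and $1\le k\le TN$,
\[
 \sum_{|\mu|=k}M_k(\mu)\Phi_N(\mu)^{1+\eta}\le C\Big(\frac1N+\dist\Big(\frac kN,\N\Big)\Big)^{\eta-1}.
\]
\end{lemma}

\begin{proof}
We may assume $\mu'_1\le N$. Let $n\le2T$ be the number of columns longer than $N/2$. For $j\le n$ put
\[
 h_j=\mu'_j,\qquad d_j=N-h_j,\qquad u_j=(d_j+1)/N\le1.
\]
A box outside these columns has $c(\square)\ge-\theta N/2$, so its factor in $\Phi_N$ is $1+O(1/N)$. Column $j\le n$ contributes
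\[
 \prod_{i=1}^{h_j}\Big(1+\frac{1-\kappa}{N-i+\kappa j}\Big)\le Cu_j^{\kappa-1}.
\]
Consequently
\begin{equation}\label{eq:Phibound}
 \Phi_N(\mu)^{1+\eta}\le C\prod_{j\le n}u_j^{\kappa-1-\eta}.
\end{equation}
The partitions with $n=0$ contribute $O(1)$, which is within the asserted bound.

Fix $n\ge1$, and remove the first $n$ columns by Lemma~\ref{lem:remove}. In the factor $I_\kappa$ attached to column $i$, the boxes of column $j$, for $i<j\le n$, contribute at most
\[
 C\Big(\frac{h_i-h_j+1}N\Big)^{2\kappa}\le Cu_j^{2\kappa}.
\]
All other boxes contribute at most one. Put $\chi=\kappa n^2$, $d=\sum_jd_j$, and $e=k-nN+d\ge0$, the size of the remaining partition. The upper bound in \eqref{eq:stirling} is uniform for parameters in compact sets. Together with \eqref{eq:wsum}, it shows that the $M_k$-probability of given $d_1,\ldots,d_n$ is at most
\[
 CN^{-n}\Big(\frac{e+1}N\Big)^{\chi-1}\prod_{j\le n}u_j^{2\kappa(j-1)}.
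\]

Multiply this by \eqref{eq:Phibound}. The exponent of $u_j$ becomes $a_j-1$, where $a_j=\kappa(2j-1)-\eta\ge\eta$. With $A=\sum_ja_j$, Vandermonde's convolution gives
\[
 \sum_{d_1+\cdots+d_n=d}\ \prod_j(d_j+1)^{a_j-1}\le C(d+1)^{A-1}.
\]
Now use $A,\chi\ge\eta/2$ and $d,e\le CN$, and put $D=|e-d|=|k-nN|$. The total contribution of this value of $n$ is at most
\begin{align*}
 \frac CN\sum_d\Big(\frac{d+1}N\Big)^{A-1}\Big(\frac{e+1}N\Big)^{\chi-1}
 &\le CN^{1-\eta}\sum_{g\ge1}g^{\eta/2-1}(g+D)^{\eta/2-1}\\
 &\le C\Big(\frac{1+D}N\Big)^{\eta-1}.
\end{align*}
Summing over $n\le2T$ completes the proof.
\end{proof}

The next lemma controls large momenta and allows us to pass to moments of $\Sine_\beta$. It uses the comparison of scalar products from \cite{JM}.

\begin{lemma}\label{lem:tail}
Fix $\beta>0$. The number of angles in an arc of length $1/N$ has a fourth moment bounded in $N$. Moreover, $\sum_{k=k_0}^{k_0+N}\E|p_k|^2\le CN^2$ for all $k_0\ge1$.
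\end{lemma}

\begin{proof}
Let $N\ge8$ and $K=\lfloor N/4\rfloor$. The Fej\'er kernel $F(\varphi)=\sum_{|k|<K}(1-|k|/K)\ee^{\ii k\varphi}$ is nonnegative, and it is at least a constant times $N$ for $|\varphi|\le1/N$. Write
\[
 Y:=\frac1N\sum_jF(\varphi_j)=1+2\Re X,\qquad X:=\frac1N\sum_{0<k<K}\Big(1-\frac kK\Big)p_k.
\]
The symmetric function $X^2$ has degree at most $N/2$, and $\Phi_N(\mu)\le C$ for $|\mu|\le N/2$. By \eqref{eq:norm},
\[
 \E|X|^4\le C\langle X^2,X^2\rangle=2C\langle X,X\rangle^2\le C'.
\]
So $\E Y^4$ is bounded, which gives the first claim. By rotation invariance, the sums $p_k=\sum_j\ee^{\ii k\varphi_j}$, $k\in\mathbb Z$, are orthogonal. Hence
\[
 \frac1{N^2}\sum_{|k|<K}\Big(1-\frac{|k|}K\Big)^2\E|p_{k_0+k}|^2
 =\E\Big|\frac1N\sum_jF(\varphi_j)\ee^{\ii k_0\varphi_j}\Big|^2\le\E Y^2.
\]
A bounded number of windows $|k|\le K/2$ cover any interval of length $N$.
\end{proof}

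\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k/N\to\tau\notin\N$. By Theorem~\ref{thm:KOO} and Skorokhod's theorem, we may realize partitions $\mu^N$ of law $M_k$ so that $\omega(\mu^N)/N\to\omega$ almost surely, where $\omega$ has law $\Pi_{\theta,\tau}$. Proposition~\ref{prop:local} with $(m,n)=(0,1)$ shows that $y_1\ne1$ almost surely. For bounded continuous $g$, Lemma~\ref{lem:box} therefore gives
\[
 \Phi_N(\mu^N)g(\En_N(\mu^N))\longrightarrow\Phi(\omega)g(\En(\omega))\qquad\text{almost surely}.
\]
These variables are bounded if $\theta\le1$, and uniformly integrable by Lemma~\ref{lem:UI} if $\theta>1$. Passing to the limit in \eqref{eq:finite} and using Lemma~\ref{lem:dust} proves \eqref{eq:main}.

By Fatou's lemma, $\int\Phi^{1+\eta}d\Pi_{\theta,\tau}$ is locally bounded in $(\theta,\tau)$ for $\tau\notin\N$. The integrand in \eqref{eq:main} is jointly continuous in $(\theta,\omega)$ off the null set $\{y_1=1\}$. The continuity of $\sigma_\tau$ now follows from Theorem~\ref{thm:number} by the same argument.

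For large $N$, the Fourier coefficients of $\varphi\mapsto f(N\varphi)$ are $\hat f(k/N)/(2\pi N)$. Since $\Ham_N$ is real and commutes with rotations, the covariance in \eqref{eq:cov} equals
\[
 \frac1{2\pi^2N}\sum_{k\ge1}|\hat f(k/N)|^2\int\ee^{-tE}\sigma_{N,k}(dE).
\]
Regard this as an integral over $\tau$, with $k=\lceil N\tau\rceil$. On bounded intervals, the integrand is dominated by the integrable function $C\dist(\tau,\N)^{\eta-1}$. The contribution of large $\tau$ is uniformly small, by Lemma~\ref{lem:tail} and the decay of $\hat f$. This proves \eqref{eq:cov}. Lemma~\ref{lem:tail} and Fatou's lemma also give $\sup_{T\ge0}\int_T^{T+1}S_\beta<\infty$.

At $t=0$, the fourth-moment bound shows that the left-hand side of \eqref{eq:cov} is the variance of the corresponding linear statistic of $\Sine_\beta$. The function $\rhoS_\beta(0,\cdot)$ is even, bounded, and continuous away from zero \cite[Theorems~1 and~3]{QuValko}. Polarization therefore gives the identity of tempered distributions
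\[
 2\pi\delta_0(\lambda)+4\pi^2\rhoS_\beta(0,\lambda)-1=\int_\R S_\beta(|\tau|)\ee^{\ii\lambda\tau}d\tau.
\]
Convolve it with the heat kernel and let the time tend to zero. This proves \eqref{eq:rho}.
\end{proof}

\section{Support and edge singularities}\label{sec:edge}

We use the Laguerre case of Selberg's integral \cite[Chapter~4]{ForresterBook}. For $\Re b>0$ and $U=u_1+\cdots+u_\ell$, it reads
\begin{equation}\label{eq:selberg}
 \int_{0<u_1<\cdots<u_\ell}\ee^{-bU}\Delta(u)^{2\kappa}\prod_ju_j^{\kappa-1}\,du
 =\Lambda_\ell\,b^{-\kappa\ell^2},\qquad
 \Lambda_\ell:=\prod_{j=1}^\ell\frac{\Gamma(j\kappa)^2}{\Gamma(\kappa)}.
\end{equation}
The constants combine as
\begin{equation}\label{eq:constants}
 C_{0,\ell+1}\Lambda_\ell=\Gamma(1+\kappa)G_\ell^2\quad(\ell\ge0),\qquad
 \kappa\ell^2C_{0,\ell}\Lambda_\ell=\Gamma(1+\ell\kappa)^2G_{\ell-1}^2\quad(\ell\ge1).
\end{equation}

\begin{lemma}\label{lem:push}
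Let $\pi(dv)$ be a finite measure, $q(v)$ a bounded real function, and $a>0$. Let $B(\varrho,v)$ be bounded and holomorphic in a disc $|\varrho|<\varrho_0$, with $B(0,v)=B_0$. For small $\varrho_1>0$, the image of the measure $\mathbf 1_{\{0<\varrho<\varrho_1\}}\varrho^{a-1}B(\varrho,v)\,d\varrho\,\pi(dv)$ under $\varepsilon=\varrho+q(v)\varrho^2$ has density $\varepsilon^{a-1}h(\varepsilon)$ near $0$. The function $h$ is analytic at $0$, and
\[
 h(0)=\frac{B_0}{\Gamma(a)}\int_0^\infty\!\!\int\ee^{-\varrho}\varrho^{a-1}\,\pi(dv)\,d\varrho.
\]
\end{lemma}

\begin{proof}
The inverse map $\varrho(\varepsilon,v)=\varepsilon+O(\varepsilon^2)$ is holomorphic in a disc independent of $v$. Changing variables gives $h(\varepsilon)=\int(\varrho/\varepsilon)^{a-1}B(\varrho,v)\,\partial_\varepsilon\varrho\,\pi(dv)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
\emph{Range and absolute continuity.} On the compact set $\Omega_\tau\cap\{y_1\le1\}$, consider the continuous function
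\[
 \En=\theta\tau+\sum_ix_i^2-\theta\sum_jy_j^2.
\]
Its maximum $E_+$ is attained only at $x=(\tau,0,\ldots)$, $y=0$. Its minimum $E_-$ is attained only at $x=0$, $y=(1,\ldots,1,r,0,\ldots)$, with $\ell$ ones. So $\sigma_\tau$ is carried by $[E_-,E_+]$, and its behavior near each endpoint is determined by an arbitrarily small neighborhood of the corresponding point.

On $\{y_1>0\}$, apply Proposition~\ref{prop:local} with $(m,n)=(0,1)$. For fixed $\xi$, the energy $\theta\tau-\theta(\tau-s)^2+s^2p_2(\xi)$ is a nonconstant polynomial in $s$. This event therefore contributes an absolutely continuous measure. The same holds on $\{x_1>0\}$, by transposition. By Lemma~\ref{lem:dust}, the union of these two events has full measure.

\emph{The upper edge.} The transposed case $(0,1)$ of \eqref{eq:local} shows that, near the maximum point, $\kappa\tau\Phi\,d\Pi_{\theta,\tau}$ equals
\[
 \tau^2(\tau-s)^{-1-\theta}\,\ee^{2\theta L_{s\xi}(-1/(\tau-s))}\,\Phi\;s^{\theta-1}\,ds
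\]
times a probability measure in $\xi$. Here $x_1=\tau-s$, and
\[
 E_+-\En=2\tau s-s^2(1+p_2(\xi)).
\]
The factor multiplying $s^{\theta-1}$ is holomorphic and bounded for small $s$, uniformly in $\xi$. At $s=0$ it equals $\tau^{1-\theta}(1+\kappa\tau)^{\theta-1}$. Lemma~\ref{lem:push} with $\varrho=2\tau s$ completes the proof of (i).

\emph{The support.} If $G_\ell\ne0$, then $C_{1,\ell+1}>0$. Consider the convex set
\[
 x_1>0,\qquad 1>y_1>\cdots>y_{\ell+1}>0,\qquad x_1+y_1+\cdots+y_{\ell+1}=\tau.
\]
By Proposition~\ref{prop:local} with $(m,n)=(1,\ell+1)$, it lies in the support of $\Phi\,d\Pi_{\theta,\tau}$. Its closure contains both extremal points. Thus $\En$ takes every value in $(E_-,E_+)$ on this set.

\emph{The lower edge.} Apply \eqref{eq:local} with $(m,n)=(0,\ell+1)$, so that $\chi=\kappa(\ell+1)^2$. Use the coordinates $u_j=1-y_j$ for $j\le\ell$, together with $s$. Then $y_{\ell+1}=r+U-s$, and the Jacobian is one. Near the minimum point,
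\[
 \kappa\tau\Phi\,d\Pi_{\theta,\tau}
 =B(u,s,\xi)\,\Delta(u)^{2\kappa}\prod_{j\le\ell}u_j^{\kappa-1}\,\frac{s^{\chi-1}}{\Gamma(\chi)}\,du\,ds\,\Pi^{\ell+1}(d\xi)
\]
on $0<u_1<\cdots<u_\ell$, $s>0$. The factor $B$ is holomorphic and bounded for small $(u,s)$, uniformly in $\xi$. Its value at the origin is
\[
 B_0=\kappa\tau^2C_{0,\ell+1}\,r^{-1-\kappa(2\ell+1)}(1-r)^{\kappa(2\ell+1)-1}.
\]
The measure multiplying $B$ is homogeneous of degree $\kappa\ell^2+\chi=a$ in $(u,s)$. The difference $\En-E_-$ is the sum of
\[
 \varrho:=2\theta\bigl((1-r)U+rs\bigr)
\]
and a quadratic form in $(u,s)$ with bounded coefficients. Apply Lemma~\ref{lem:push} with $v=(u/\varrho,s/\varrho,\xi)$. By \eqref{eq:selberg},
\[
 h_-(0)=\frac{B_0\Lambda_\ell}{\Gamma(a)}\bigl(2\theta(1-r)\bigr)^{-\kappa\ell^2}(2\theta r)^{-\kappa(\ell+1)^2}.
\]
The first identity in \eqref{eq:constants} turns this into the value stated in (ii).

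\emph{Integer momenta.} On the compact set $\{|\tau-\ell|\le\frac12,\ y_1\le1\}$, the energy is nonnegative and vanishes only when $\tau=\ell$ and $y_1=\cdots=y_\ell=1$. Since $S_\beta$ is locally integrable, the complement of a neighborhood of this point contributes $O(\ee^{-\delta t})$ for some $\delta>0$.

In the neighborhood, apply \eqref{eq:local} with $(m,n)=(0,\ell)$ and $\chi=\kappa\ell^2$. With $u_j=1-y_j$, we have
\[
 \tau=\ell-U+s,\qquad \En=\theta(U+s)+O\bigl((U+s)^2\bigr).
\]
The measure $\kappa\tau\Phi\,d\Pi_{\theta,\tau}\,d\tau$ becomes
\[
 \kappa\ell^2C_{0,\ell}\bigl(1+O(U+s)\bigr)\,\Delta(u)^{2\kappa}\prod_ju_j^{\kappa-1}\,\frac{s^{\chi-1}}{\Gamma(\chi)}\,du\,ds\,\Pi^\ell(d\xi).
\]
Rescale $(u,s)$ by $1/t$. Dominated convergence and \eqref{eq:selberg} show that the integral in (iii) is
\[
 \kappa\ell^2C_{0,\ell}\Lambda_\ell\,\ee^{\ii\ell\lambda}(\theta t+\ii\lambda)^{-\chi}(\theta t-\ii\lambda)^{-\chi}+o(t^{-2\chi}).
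\]
The second identity in \eqref{eq:constants} finishes the proof.
\end{proof}

\section{Duality and identification of the Taylor coefficients}\label{sec:coeff}

\begin{lemma}\label{lem:dyck}
For $j\ge1$ and $u\in\C$,
\[
 \sum_{|\mu|=j}M_j(\mu)\,(u)_\mu
 =\sum_{\text{\rm Dyck paths of length }2j}\ \prod_{i\ge1}\bigl(u-(i-1)\theta\bigr)\up{n_{2i-1}}(-i\theta)\up{n_{2i}}.
\]
\end{lemma}

\begin{proof}
We compute a moment of the Laguerre ensemble in two ways. Let $m>j$ be an integer and let $u>\theta(m-1)$. Let $B$ be an $m\times m$ lower bidiagonal matrix with independent positive entries, where $B_{i,i}^2$ and $B_{i+1,i}^2$ are standard gamma variables of shapes $u-(i-1)\theta$ and $(m-i)\theta$. By \cite{DE}, the eigenvalues $\zeta_i$ of $BB^T$ have density proportional to
\[
 \Delta(\zeta)^{2\theta}\prod_i\zeta_i^{u-\theta(m-1)-1}\ee^{-\zeta_i},
\]
and the spectral weights at the first coordinate vector are exchangeable and independent of them. Hence
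\[
 \frac1m\E\,p_j(\zeta)=\E\bigl[(BB^T)^j\bigr]_{1,1}
 =\sum_{\text{Dyck paths}}\ \prod_{i\ge1}\bigl(u-(i-1)\theta\bigr)\up{n_{2i-1}}\bigl((m-i)\theta\bigr)\up{n_{2i}}.
\]
The second equality is the expansion of the matrix product over paths.

The Laguerre limit of Kadell's integral \cite{Kadell}, recorded in \cite[Chapter~12]{ForresterBook}, states that $\E P_\mu(\zeta)=(u)_\mu(m\theta)_\mu/H'_\mu$. By \eqref{eq:cauchy},
\[
 \frac1m\E\,p_j(\zeta)=\sum_{|\mu|=j}\frac{\theta j\,(u)_\mu}{H_\mu H'_\mu}\prod_{\square\ne(1,1)}c(\square)\bigl(m\theta+c(\square)\bigr).
\]
Both expressions are polynomials in $(u,m)$, so they agree identically. Set $m=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Define, with principal branches,
\[
 f_\theta(v):=\int\prod_i(1+vx_i)^{\theta-1}\prod_j(1-\theta vy_j)^{\kappa-1}\,d\Pi_{\theta,1}.
\]
Since $\sum_ix_i+\sum_jy_j=1$, the integrand is holomorphic in the stated domain and bounded on its compact subsets, uniformly in $(x,y)$. For $\tau<1$ the indicator in $\Phi$ equals one, so Theorem~\ref{thm:main} gives $S_\beta(\tau)=\kappa\tau f_\theta(\kappa\tau)$. Exchanging $x$ and $y$ and using \eqref{eq:transpose} gives the functional equation.

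For $|v|<\min(1,\kappa)$, the integrand is $\exp\bigl((1-\theta)\sum_rp_r(\omega)(-v)^r/r\bigr)$. By \eqref{eq:binomial} and \eqref{eq:KOO}, the coefficient of $(-v)^j/j!$ in $f_\theta$ is, for $j\ge1$,
\[
 \sum_{|\mu|=j}M_j(\mu)\,(1-\theta)_\mu.
\]
By Lemma~\ref{lem:dyck}, this equals $Q_j(-\theta)$.

Definition \eqref{eq:Q} shows that $Q_j$ has nonnegative integer coefficients and that $Q_j(0)=j!$. The functional equation gives $Q_j(b)=b^jQ_j(1/b)$. Thus $Q_j$ is palindromic of degree exactly $j$.
\end{proof}

\section{Discussion}

Formula \eqref{eq:main} separates the two roles of $\beta$. The weight $\Phi$ and the energy $\En$ are elementary functions of it. All arithmetic dependence is in the scale-invariant law $\Pi_{\theta,\tau}$. After $m$ particles and $n$ holes have been removed, the rest is governed by the $z$-measure with $z=n-m\theta$, and the removal can terminate only when this number vanishes.

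\paragraph{Classical values.}
For $\beta=2$, Theorem~\ref{thm:number} gives one particle and one hole, with $y_1$ uniform on $[0,\tau]$. Hence $S_2(\tau)=\min(\tau,1)$, which is the sine-kernel formula. The first polynomials \eqref{eq:Q} are
\[
 Q_1=1+b,\qquad Q_2=2(1+b)^2,\qquad Q_3=(1+b)(6+11b+6b^2).
\]
They agree with \cite{FJM}. At $b=-\frac12$ they give the first terms of $S_1(\tau)=2\tau-\tau\log(1+2\tau)$.

\paragraph{Relation to large-distance asymptotics.}
For $\beta>2$, Assiotis \cite{Assiotis} proved that
\[
 4\pi^2\rhoS_\beta(0,\lambda)-1=2\Gamma(1+\kappa)^2\lambda^{-2\kappa}\cos\lambda+o(\lambda^{-2\kappa}).
\]
The same exponent and amplitude appear in Theorem~\ref{thm:edge}(iii) with $\ell=1$. That statement concerns a different regime, in which time tends to infinity, and its proof is independent of \cite{Assiotis}.

\paragraph{Remaining questions.}
Our results show that the Qu--Valk\'o representation and \eqref{eq:rho} define the same function, because both describe $\Sine_\beta$. They do not give a direct transformation between the two, of the kind found in \cite{Fang} for even $\beta$. We also do not prove the observation of \cite{FJM}, made in low degrees, that the zeros of $Q_j$ lie on the unit circle.

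\end{document}
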